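\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}, itemsep=.7ex}
\setlist[itemize]{leftmargin=*, itemsep=.7ex, label=$\circ$}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\bH}{\mathbf H}
\newcommand{\cD}{\mathcal D}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frl}{\mathfrak l}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
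\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\MT}{MT}

\title[Uniformization and the \'etale homotopy type]{Uniformization by bounded symmetric domains and the \'etale homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a compact connected Shimura variety of adjoint type, with universal cover $\cD$, and let $X$ be a compact K\"ahler manifold with the same \'etale (= profinite) homotopy type as $Y$.
We prove that $X$ is uniformized by $\cD$ as well, for a class of domains that includes the polydiscs of dimension at least three and all domains of Dynkin type $B$, $C$ or $E$ and rank at least seven.
No compatibility with Galois actions or Hodge structures is assumed.
\end{abstract}

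\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is concerned with recognizing quotients of a bounded symmetric domain $\cD$ from their \'etale topology.
Let $Y = \Gamma \bs \cD$ be a smooth compact quotient and let $X$ be a compact K\"ahler manifold.
Two classical theorems guarantee that $X$ is again a quotient of $\cD$.
The first applies if $X$ is homotopy equivalent to $Y$, and the second if $X$ is conjugate to $Y$ under an automorphism of $\C$.
In both situations, $X$ and $Y$ have the same profinite homotopy type.
We ask whether this alone is enough:
\begin{center}
\emph{Is uniformization by $\cD$ an invariant of the profinite homotopy type?}
\end{center}
For a projective manifold, the profinite homotopy type is the \'etale homotopy type of Artin and Mazur~\cite{AM69}.

The closest results in the literature are the following.
\begin{itemize}
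\item The case of a genuine homotopy equivalence is the strong rigidity theorem of Siu~\cite{Siu80, Siu81}. Irreducible quotients of polydiscs were treated by Jost--Yau~\cite{JY85} and Mok~\cite{Mok85}.
\item The case of conjugate varieties is a theorem of Kazhdan~\cite{Kaz83}. For compact quotients, Simpson gave a Hodge-theoretic proof~\cite[\S9]{Sim88}.
\item Hughes, Llosa Isenrich, Py, Stover and Vidussi ask to what extent an aspherical projective manifold with residually finite fundamental group is determined by its algebraic fundamental group~\cite[Question~1.1]{HLPSV25}. They answer this for products of curves and their finite \'etale quotients, see also~\cite{Cat25}. Stover raises a similar recognition problem for fake projective planes~\cite[\S1]{Sto22}.
\item In the negative direction, the profinite completion of a higher rank lattice determines neither the ambient Lie group~\cite{Aka12} nor whether the lattice is a K\"ahler group~\cite{DHZ26}.
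\end{itemize}

The methods behind the positive results do not apply to our question.
There is no continuous map $X \to Y$ that could be made harmonic, there is no correspondence between holomorphic bundles on $X$ and on $Y$, and an irreducible quotient of higher rank has no irrational pencils.
We work in the following situation.

\begin{setup} \label{std}
Let $\bH$ be a $\Q$-simple adjoint group whose symmetric space $\cD$ is a bounded symmetric domain of dimension $n$ and rank at least two.
Write $\bH_\C \cong G^e$ with $G$ simple, and $\bH(\Q)^+ \coloneqq \bH(\Q) \cap \bH(\R)^\circ$.
Let $\Gamma \subset \bH(\Q)^+$ be a torsion-free congruence subgroup, that is, an arithmetic subgroup containing $\bH(\Q)^+ \cap U$ for some compact open subgroup $U \subset \bH(\Af)$.
We assume that $Y \coloneqq \Gamma \bs \cD$ is compact.
Finally, $X$ is a connected compact K\"ahler manifold with the same profinite homotopy type as $Y$.
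\end{setup}

Let $\mathsf d(G)$ be the set of dimensions of the irreducible domains that belong to real forms of $G$:
\[ \begin{array}{c|cccccc}
G & A_{N-1} & B_l & C_l & D_l & E_6 & E_7 \\ \hline
\rule{0pt}{2.6ex} \mathsf d(G) & a(N-a),\ 0 < a < N & 2l-1 & \frac{l(l+1)}2 & 2l-2,\ \frac{l(l-1)}2 & 16 & 27
\end{array} \]

\begin{dfn}[Admissible domains] \label{adm}
Let $d_1, \dots, d_m$ be the dimensions of the irreducible factors of $\cD$.
We call $\cD$ \emph{admissible} in each of the following two cases.
\begin{enumerate}
\item\label{adm.red} We have $m \ge 2$, $\rk \cD \ge 3$ and $n > \max \mathsf d(G)$, and no sum of two or more of the $d_i$ lies in $\mathsf d(G)$.
\item\label{adm.irr} We have $m = 1$, and $\cD$ belongs to $\mathrm{SU}(p, q)$ with $5 \le p \le q \le p + 1$, to $\mathrm{Sp}(2g, \R)$ with $g \ge 7$, to $\mathrm{SO}^*(2g)$ with $g \ge 8$, or to $E_{7(-25)}$.
\end{enumerate}
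\end{dfn}

For these domains, the question has a positive answer.

\begin{thm}[Uniformization from the \'etale homotopy type] \label{main}
In Setup~\ref{std}, assume that $\cD$ is admissible.
Then the universal cover of $X$ is biholomorphic to $\cD$.
In particular, $X$ is projective and aspherical, $\pi_1(X)$ is residually finite, and $X$ has the same Chern numbers as $Y$.
\end{thm}

The conclusion cannot be improved to a homeomorphism $X \approx Y$, because conjugate Shimura varieties may have different fundamental groups~\cite{MS10}.
Nor is it enough to know the fundamental group and the dimension of $X$, as one sees from a smooth ample divisor of large degree in $Y \times \mathbb P^1$.

\subsection*{Outline of proof}

We first construct a period map from $X$ to a second Shimura variety, whose group agrees with $\bH$ at all finite primes.
Admissibility plays no role here.

\begin{thm}[Existence of a period map] \label{period}
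In Setup~\ref{std}, the manifold $X$ is projective.
After replacing $X$ and $Y$ by corresponding finite \'etale covers, there exist
\begin{enumerate}
\item a $\Q$-simple adjoint group $\bH'$ whose symmetric space $\cD'$ is a bounded symmetric domain,
\item a representation $\rho \colon \pi_1(X) \to \bH'(\Q)^+$ whose image is Zariski dense and contained in an arithmetic subgroup,
\item for each prime $\ell$, an isomorphism $u_\ell \colon \bH_{\Q_\ell} \to \bH'_{\Q_\ell}$ taking the $\ell$-adic closure of $\Gamma$ onto that of $\rho(\pi_1(X))$, and
\item a $\rho$-equivariant, generically immersive holomorphic map $\Phi \colon \wt X \to \cD'$.
\end{enumerate}
\end{thm}

A priori, $\cD'$ may be much larger than $\cD$, since the finite primes do not tell which real factors of a group are compact.
This is the main difficulty.
In Section~\ref{sec domain} we prove that for admissible $\cD$, we have $\cD' \cong \cD$ and $\Phi$ has discrete fibres.
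The idea is that the Ax--Schanuel theorem makes many intersection numbers on $X$ strictly positive.
If $\cD'$ had an extra factor, the cohomology ring of $Y$ would force one of them to vanish.
It then remains to rule out ramification.

\begin{thm}[Absence of ramification] \label{etale}
In the situation of Theorem~\ref{period}, suppose that $\cD' \cong \cD$ and that $\Phi$ has discrete fibres.
Then $\Phi$ is an isomorphism.
\end{thm}

\subsection*{Applications: the individual domains}

We now spell out Theorem~\ref{main} type by type.
Throughout, $X$ and $Y$ are as in Setup~\ref{std}.
The first statement concerns quaternionic Shimura varieties.
It is a counterpart for irreducible lattices of~\cite[Theorem~A]{HLPSV25}, under a different hypothesis on $X$.

\begin{cor}[The polydisc] \label{polydisc}
If $Y$ is uniformized by the polydisc of dimension $n \ge 3$, then so is $X$.
\end{cor}

\begin{cor}[Types $B$, $C$ and $E$] \label{BCE}
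Assume that $G$ is of type $B_l$ or $C_l$ with $l \ge 2$, or of type $E_6$ or $E_7$.
Then $\wt X \cong \cD$, except possibly if $\cD$ is a single Lie ball, a single Siegel space of genus at most $6$, or the $16$-dimensional exceptional domain.
In particular, $\wt X \cong \cD$ whenever $\rk \cD \ge 7$.
\end{cor}

\begin{cor}[Types $A$ and $D$] \label{AD}
Let $\cD = \cD_0^m$.
Then $\wt X \cong \cD$ in the following cases.
\begin{enumerate}
\item $\cD_0$ belongs to $\mathrm{SU}(p, q)$ with $2 \le p \le q \le p + 1$, and $m \ge 2$ or $p \ge 5$.
\item $\cD_0$ belongs to $\mathrm{SO}^*(2g)$ with $g \ge 4$, and $m \ge 2$ or $g \ge 8$.
\item\label{balls} $\cD_0$ is the ball of dimension $q$, where $q$ is a prime power, $m \ge 3$ and $4mq > (q + 1)^2$.
\end{enumerate}
\end{cor}

\begin{rem}[What remains open]
We do not settle the question for non-admissible domains, such as a single Lie ball or a single domain of type $\mathrm{SU}(p, q)$ with $q \ge p + 2$.
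We also do not answer the questions of~\cite{HLPSV25, Sto22} in their original form, where $X$ is assumed aspherical and only $\wh{\pi_1(X)}$ is prescribed.
The congruence assumption on $\Gamma$ is needed only for Theorem~\ref{etale}.
The congruence subgroup property, which is unknown for many of the groups in question, is never used.
\end{rem}

\section{Preliminaries on homotopy types and homogeneous spaces}

\subsection{Profinite homotopy types}

Two finite complexes have the same profinite homotopy type if their profinite completions in the sense of~\cite[\S3]{AM69} are isomorphic.
Such an isomorphism identifies the profinite completions of the fundamental groups, and it identifies cohomology with finite local coefficients, functorially and multiplicatively~\cite[\S4]{AM69}.
Write $\pi \coloneqq \pi_1(X)$.
Taking inverse limits, we obtain the following facts, which are all that we use.
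\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} There is an isomorphism $\wh\pi \cong \wh\Gamma$. We fix it once and for all.
\item\label{H2} For every continuous representation $V$ of $\wh\pi = \wh\Gamma$ over a finite extension of $\Q_\ell$, we have $H^i(X, V) \cong H^i(Y, V)$.
\item\label{H3} The graded algebras $H^*(X, \Q_\ell)$ and $H^*(Y, \Q_\ell)$ are isomorphic. Hence so are $H^*(X, \C)$ and $H^*(Y, \C)$. In particular, $\dim X = n$ and $\chi(X) = \chi(Y)$.
\end{enumerate}
By Shapiro's lemma, the same statements hold for the covers of $X$ and $Y$ defined by any open subgroup of $\wh\Gamma$.
The isomorphism in~\ref{H3} need not respect the real structure or the Hodge decomposition.

\subsection{Arithmetic groups} \label{sec level}

Let $\varphi \colon \wt\bH \to \bH$ be the simply connected cover.
Shrink $U$ so that $U = \prod_\ell U_\ell$ with $U_3$ torsion-free, and put $C_\ell \coloneqq \varphi^{-1}(U_\ell)$.
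Then $C \coloneqq \prod_\ell C_\ell$ is compact and open in $\wt\bH(\Af)$.
Our theorems are insensitive to finite \'etale covers, and $\wt\bH(\R)$ is connected.
We therefore assume from now on that
\begin{equation} \label{level}
\Gamma = \varphi \big( \wt\bH(\Q) \cap C \big).
\end{equation}
By strong approximation~\cite[Theorem~7.12]{PR94}, the closure of $\Gamma$ in $\bH(\Q_\ell)$ is then $\varphi(C_\ell)$.

We call two homomorphisms to $G(\C)$ \emph{equivalent} if they differ by an algebraic automorphism of $G$.

\begin{thm}[Superrigidity, {\cite[Ch.~VIII]{Mar91}}] \label{superrigid}
Up to equivalence there are exactly $e$ homomorphisms $\Gamma \to G(\C)$ with Zariski dense image, namely the components of the inclusion $\Gamma \subset \bH(\C) = G(\C)^e$. \qed
\end{thm}

The next statement combines Matsushima's formula~\cite[Ch.~VII]{BW00} with the classification of unitary representations with cohomology~\cite[Theorem~5.6 and \S8]{VZ84}.

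\begin{thm}[Vanishing] \label{vanishing}
Let $V$ be a nontrivial irreducible representation of $\bH_\C$.
\begin{enumerate}
\item\label{van.1} $H^1(Y, V) = 0$.
\item\label{van.2} If the highest weight of $V$ is regular, then $H^i(Y, V) = 0$ for $i \ne n$.
\item\label{van.3} For $i < \rk \cD$, the space $H^i(Y, \C)$ is the space of $\bH(\R)^\circ$-invariant $i$-forms on $\cD$. Its dimension is the Betti number $b_i(\check\cD)$ of the compact dual. This also holds for $i < g - 1$ if $\cD$ belongs to $\mathrm{SO}^*(2g)$ with $g \ge 8$, and for $i < 11$ if $\cD$ belongs to $E_{7(-25)}$. \qed
\end{enumerate}
\end{thm}

\subsection{Schubert cells} \label{sec schubert}

Let $L$ be a complex semisimple group with a grading $\frl = \bigoplus_k \frl^k$ of its Lie algebra, and set $F^k \coloneqq \bigoplus_{i \ge k} \frl^i$.
Let $\check\cD = L/P$, where $\Lie P = F^0$, and let $o$ be the base point.
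The \emph{horizontal distribution} is the $L$-invariant subbundle of the tangent bundle with fibre $F^{-1}/F^0$ at $o$.
The Killing form identifies the cotangent space at $o$ with $F^1$, and the annihilator of the horizontal subspace with $F^2$.

Choose a Cartan subalgebra in $\frl^0$ and a system $R^+$ of positive roots, all of degree $\ge 0$.
For $w$ in the Weyl group, the set $R_w \coloneqq R^+ \cap w(-R^+)$ has cardinality equal to the length of $w$.
Let $\Omega_w \subset \check\cD$ be the orbit of $o$ under the Borel subgroup with roots $w(-R^+)$.
The orthogonal complement of a Borel subalgebra is its nilradical, so the conormal space of $\Omega_w$ at $o$ is
\begin{equation} \label{conormal}
N^*_{\Omega_w, o} = \big\langle\, e_\alpha \;\big|\; \alpha \in R_w,\ \deg \alpha \ge 1 \,\big\rangle,
\end{equation}
where the $e_\alpha$ are root vectors.

\begin{thm}[Kostant, {\cite[Theorem~5.14]{Kos61}}] \label{kostant}
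Assume that $F^2 = 0$.
Let $W_k$ be the set of elements $w$ of length $k$ for which $R_w$ consists of roots of degree one.
Then $|W_k| = b_{2k}(\check\cD)$, and the bundle of holomorphic $k$-forms on $\check\cD$ is a direct sum $\bigoplus_{w \in W_k} \mathcal U_w$ of irreducible, pairwise non-isomorphic homogeneous bundles.
The fibre of $\mathcal U_w$ at $o$ contains $\bigwedge_{\alpha \in R_w} e_\alpha$. \qed
\end{thm}

By~\eqref{conormal} and homogeneity, $\Omega_w$ has codimension $k$ for $w \in W_k$, and $\mathcal U_w$ contains the determinant of the conormal bundle of every translate $g \Omega_w$.

\subsection{The Ax--Schanuel theorem}

Let $\MT(h)$ denote the Mumford--Tate group of a Hodge structure $h$.
A \emph{weak Mumford--Tate domain} is an orbit $\mathbf M(\R) \cdot h$, where $\mathbf M$ is a normal $\Q$-subgroup of $\MT(h)$.
We need the following special case of the theorem of Bakker and Tsimerman.

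\begin{thm}[{\cite[Theorem~1.1]{BT19}}] \label{AS}
Consider a polarized $\Z$-VHS on a projective manifold $X$ of dimension $n$, whose monodromy is Zariski dense in the generic Mumford--Tate group.
Let $\Phi \colon \wt X \to \cD' \subset \check\cD'$ be the period map to the corresponding Mumford--Tate domain.
Let $T \subset \check\cD'$ be a closed irreducible subvariety of codimension $c$, and let $A$ be an irreducible component of $\Phi^{-1}(T)$.
If $\dim A > n - c$, then $\Phi(A)$ lies in a proper weak Mumford--Tate subdomain of $\cD'$. \qed
\end{thm}

\section{Proof of Theorem~\ref{period}}

There are five steps.
The first two produce the group $\bH'$ and a variation of Hodge structure.
The third shows that the period map is generically immersive.
The fourth is a transversality statement, which we use in the fifth to see that the period domain is symmetric.

\subsection*{Step I: the group $\bH'$}

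The counting argument in this step is due to Bridson, McReynolds, Reid and Spitler~\cite[\S4]{BMRS20} for $\mathrm{SL}_2$.
See~\cite{Spi19, LR26} for general groups.

Regard $G$ as a split $\Q$-subgroup of $\mathrm{GL}(\frg)$, where $\frg \coloneqq \Lie G$.
We claim that $\pi$ has exactly $e$ equivalence classes of Zariski dense homomorphisms to $G(\C)$.
Given finitely many inequivalent ones, their matrix entries lie in a finitely generated subring of $\C$.
This ring embeds in some $\Z_\ell$~\cite{Cas76}, and the embedding extends to an isomorphism $\C \cong \Qlb$.
The homomorphisms now extend continuously to $\wh\pi = \wh\Gamma$.
Zariski density and equivalence can be tested on any dense subgroup.
So the restrictions to $\Gamma$ are Zariski dense and inequivalent, and by Theorem~\ref{superrigid} there are at most $e$ of them.
Conversely, for any prime $\ell$ the composition
\[ r_\ell \colon \pi \longrightarrow \wh\pi = \wh\Gamma \longrightarrow \bH(\Q_\ell) \subset G(\Qlb)^e \]
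is Zariski dense, so its $e$ components are inequivalent.
This proves the claim.

Let $\rho_1, \dots, \rho_e$ represent the classes.
By Goursat's lemma, $\rho \coloneqq (\rho_v)_v$ is Zariski dense in $G^e$.
The function $\tr \Ad \rho$ is rational-valued, because $\Aut(\C)$ permutes the classes.
It equals $\tr \Ad r_\ell$, which takes values in $\Z_\ell$, for every $\ell$.
It is therefore integer-valued.
A theorem of Vinberg~\cite[Theorem~1]{Vin71} says that a Zariski dense subgroup of a semisimple group with adjoint traces in $\Z$ acts on the Lie algebra by integer matrices, in a suitable basis.
The Zariski closure of this matrix group is a $\Q$-group $\bH'$ with $\bH'_\C = G^e$ and $\rho(\pi) \subset \bH'(\Z)$.

Over $\Qlb$, the components of $r_\ell$ and those of $\rho$ are two systems of representatives for the same classes.
Hence there is an isomorphism $u_\ell \colon \bH_{\Qlb} \to \bH'_{\Qlb}$ with
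\begin{equation} \label{ul}
u_\ell \circ r_\ell = \rho.
\end{equation}
It sends a Zariski dense set of $\Q_\ell$-points to $\Q_\ell$-points, so it is defined over $\Q_\ell$.
It identifies the $\ell$-adic closures of $\Gamma$ and $\rho(\pi)$.
Taking $\ell = 3$, we see that $\rho(\pi)$ is torsion-free.

The group $\mathrm{Gal}(\overline\Q / \Q)$ permutes the $e$ simple factors of $\bH_{\overline\Q}$ and also those of $\bH'_{\overline\Q}$.
Thanks to the $u_\ell$, Frobenius elements have equally many fixed points in both actions.
By Chebotarev's theorem and Burnside's lemma, the numbers of orbits agree.
Thus $\bH'$ is $\Q$-simple.

\subsection*{Step II: the period map $\Phi$}

By~\ref{H2},~\eqref{ul} and Theorem~\ref{vanishing}\ref{van.1}, we have $H^1(X, \Ad \rho_v) = 0$.
So each $\rho_v$ is locally rigid as a homomorphism to its Zariski closure.
By~\cite[Lemmas~4.4 and~4.5]{Sim92}, such a representation underlies a polarized complex VHS, and its real Zariski closure is a real form $G_v$ of $G$.
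Zariski density gives $\bH'_\R = \prod_v G_v$.

The local system $\Ad \rho_v$ is irreducible, so its Hodge decomposition is unique up to a shift.
The bracket spans the space of invariant maps $\bigwedge^2 \frg \to \frg$, hence it has pure type.
We choose the shift so that the bracket has type $(0, 0)$.
The Hodge decomposition is then a grading of Lie algebras.
Summing over $v$, we get a $\Z$-VHS of weight zero with fibre $\Lie \bH'$, polarized by the Killing form up to sign.
Its generic Mumford--Tate group is contained in $\bH'$ and contains a finite index subgroup of the monodromy, so it equals $\bH'$.

We obtain a horizontal, $\rho$-equivariant holomorphic map
\[ \Phi = (\Phi_v)_v \colon \wt X \longrightarrow \cD' = \prod_v \cD'_v \subset \check\cD', \]
where $\cD'_v$ is an open $G_v(\R)^\circ$-orbit in a flag variety $\check\cD'_v$ of $G$.
The centralizer of a Hodge cocharacter is a connected algebraic group whose real points are compact, hence connected.
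So the stabilizer of $\cD'$ in $\bH'(\R)$ is $\bH'(\R)^\circ$, and $\rho(\pi) \subset \bH'(\Q)^+$.

\subsection*{Step III: $\Phi$ is generically immersive}

Let $S$ be a resolution of the image of $X$ in the complex manifold $\rho(\pi) \bs \cD'$, and let $s \coloneqq \dim S$.
We have to show that $s = n$.

Let $\lambda$ be the sum of the positive roots of $\bH'_\C$, and let $V_k$ be the irreducible representation of highest weight $k \lambda$, for $k \ge 1$.
It defines a polarized complex VHS on $S$ and on $X$.
Let $E_k$ be the smallest nonzero step of its Hodge filtration.
Inside the bundle $\mathbb P(E_1)$ of one-dimensional quotients over $S$, let $\varpi \colon B \to S$ be the subbundle given by the hyperplanes orthogonal to extremal weight vectors.
Its fibres are flag varieties of the Levi subgroup.
The Borel--Weil theorem gives $\varpi_* \mathcal O_B(k) = E_k$.

By Griffiths' formula~\cite[Theorem~5.2]{Gri70}, the curvature $\Theta$ of $E_1$ satisfies
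\begin{equation} \label{curv}
\big\langle \Theta(\xi, \bar\xi) z, z \big\rangle = \| \theta(\xi) z \|^2,
\end{equation}
where $\theta$ is the differential of the period map, with values in the part of $\Lie \bH'_\C$ of degree $-1$.
So $\mathcal O_B(1)$ is semipositive.
Since $\lambda$ is regular, the stabilizer of the line through an extremal weight vector $z \in E_1$ is a Borel subalgebra contained in $F^0$.
Hence $\theta(\xi) z \ne 0$ whenever $\theta(\xi) \ne 0$.
It follows that $\mathcal O_B(1)$ is strictly positive over a general point of $S$.
The holomorphic Morse inequalities~\cite{Dem85} now show that
\[ H^0(S, K_S \otimes E_k) = H^0 \big( B, \varpi^* K_S \otimes \mathcal O_B(k) \big) \ne 0 \qquad \text{for } k \gg 0. \]

A nonzero section is a holomorphic $V_k$-valued form of top degree on $S$, so it is closed.
Pull it back along $X \dashrightarrow S$ and extend it by Hartogs' theorem.
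The result is a nonzero closed form $\eta \in H^0(X, \Omega^s_X \otimes E_k)$.
Let $\kappa$ be a K\"ahler form on $X$ and let $Q$ be the flat Hermitian form on $V_k$.
As $Q$ is definite on $E_k$, we have
\[ \int_X Q(\eta, \eta) \wedge \kappa^{n-s} \ne 0. \]
By Stokes' theorem $\eta$ is not exact, so $H^s(X, V_k) \ne 0$.
On the other hand, $u_\ell$ turns $V_k$ into a representation of $\bH$ with regular highest weight.
Now~\ref{H2} and Theorem~\ref{vanishing}\ref{van.2} give $s = n$.

By~\eqref{curv}, the line bundle $\det E_1$ on $X$ is semipositive and generically positive.
So $X$ is Moishezon.
Being K\"ahler, it is projective.

\subsection*{Step IV: transversality}

Khelifa--Urbanik~\cite{KU23} use Ax--Schanuel at a Hodge generic point to produce intersections of the expected dimension, see also~\cite[\S3]{GMST24}.
We apply the same device to arbitrary subvarieties of the compact dual.

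\begin{prp}[Transversality] \label{transverse}
Let $\Omega \subset \check\cD'$ be a smooth, irreducible, locally closed algebraic subvariety of codimension $c$.
Then there are $x \in \wt X$ and $g \in \bH'(\C)$ such that $\Phi(x) \in g \Omega$ and the map
\begin{equation} \label{normal}
T_x \wt X \longrightarrow N_{g \Omega, \Phi(x)}
\end{equation}
induced by $\mathrm d \Phi$ has rank $\min(n, c)$.
\end{prp}

\begin{proof}
Since $\bH'(\C)$ is transitive on $\check\cD'$, the set
\[ I \coloneqq \big\{ (x, g) \in \wt X \times \bH'(\C) \;\big|\; g^{-1} \Phi(x) \in \Omega \big\} \]
is a complex manifold that surjects onto $\wt X$.
Choose $(x_0, g_0) \in I$ such that $\Phi$ is immersive at $x_0$ and $\MT(\Phi(x_0)) = \bH'$.
Both conditions hold for very general $x_0$.

Let $A$ be a component of $\Phi^{-1}(g_0 \overline\Omega)$ through $x_0$, and suppose that $\dim A > n - c$.
By Theorem~\ref{AS}, the set $\Phi(A)$ lies in a proper subdomain $\mathbf M(\R) \cdot h$, with $\mathbf M$ normal in $\MT(h) \subset \bH'$.
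Every point of this orbit has its Mumford--Tate group inside $\MT(h)$.
As $\Phi(x_0)$ is such a point, $\MT(h) = \bH'$.
But $\bH'$ is adjoint and $\Q$-simple, so $\mathbf M$ is trivial.
Thus $\Phi$ is constant on $A$, and $A = \{ x_0 \}$.

We have shown that the fibre of the projection $I \to \bH'(\C)$ has dimension at most $\max(n - c, 0)$ at $(x_0, g_0)$.
By semicontinuity, the same is true nearby.
At a nearby point $(x, g)$ where the projection has locally constant rank, the kernel of its differential obeys the same bound.
This kernel is the kernel of~\eqref{normal}.
\end{proof}

For $J \subset \{ 1, \dots, e \}$, take $\Omega$ to be a fibre of the projection $\check\cD' \to \prod_{v \in J} \check\cD'_v$.
We find that the generic rank of $\Phi_J \coloneqq (\Phi_v)_{v \in J}$ is
\begin{equation} \label{rank}
\rk \Phi_J = \min \Big( n,\ \sum_{v \in J} \dim \cD'_v \Big).
\end{equation}

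\subsection*{Step V: $\cD'$ is a bounded symmetric domain}

For rigid local systems of rank three, a comparable restriction on Hodge types appears in the work of Langer and Simpson~\cite{LS18}.
We use the notation of Section~\ref{sec schubert} with $L = \bH'(\C)$.

Suppose that there is a root $\beta$ of degree $\ge 2$.
Its height is at most $h_G - 1$, where $h_G$ is the Coxeter number of $G$.
The height of a positive non-simple root can be lowered by a simple reflection, and a simple root is made negative by its own reflection.
So $\beta \in R_w$ for some $w$ of length at most $h_G - 1$.
In the six columns of the table in the introduction, $h_G - 1$ equals
\[ N - 1, \quad 2l - 1, \quad 2l - 1, \quad 2l - 3, \quad 11, \quad 17. \]
In each case $h_G - 1 \le \min \mathsf d(G) \le n$.
By~\eqref{conormal}, the cell $\Omega_w$ thus has codimension at most $n$.
Proposition~\ref{transverse} says that $\Phi$ meets some translate $g \Omega_w$ transversally at some point.

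However, $e_\beta \in F^2$ is a nonzero conormal vector of $\Omega_w$ that annihilates the horizontal subspace.
By homogeneity, such a vector exists at every point of every translate of $\Omega_w$.
So a horizontal map cannot meet a translate transversally.

This contradiction shows that $F^2 = 0$.
For each $v$, either the grading of $\Lie G_v \otimes \C$ is trivial, in which case $G_v$ is compact and $\cD'_v$ is a point, or it has degrees $-1, 0, 1$, in which case $\cD'_v$ is the irreducible bounded symmetric domain of $G_v$.
Theorem~\ref{period} is proved. \qed

\section{Proof of Theorem~\ref{etale}}

We compare Euler characteristics.
The use of Killing measures in Step~I follows Kammeyer, Kionke and K\"ohl~\cite{KKK24}, and the positivity argument in Step~III is that of Liu, Maxim and Wang~\cite[\S3]{LMW20}.

\subsection*{Step I: a lattice with the same covolume as $\Gamma$}

The groups $\bH_\R$ and $\bH'_\R$ have the same noncompact factors, because $\cD \cong \cD'$.
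Both are products of $e$ real forms of $G$, so they are isomorphic.

Let $\varphi' \colon \wt\bH' \to \bH'$ be the simply connected cover, and let $C'_\ell \subset \wt\bH'(\Q_\ell)$ be the image of $C_\ell$ under the lift of $u_\ell$.
This is the full preimage of the closure of $\rho(\pi)$.
For almost all $\ell$, it is contained in $\wt\bH'(\Z_\ell)$ and it is maximal compact, since $C_\ell$ is.
So it equals $\wt\bH'(\Z_\ell)$, and $C' \coloneqq \prod_\ell C'_\ell$ is compact and open in $\wt\bH'(\Af)$.
Set
\[ \Gamma' \coloneqq \varphi' \big( \wt\bH'(\Q) \cap C' \big). \]
Since $\varphi'(C'_3) \cong \varphi(C_3)$, this lattice is torsion-free.
We claim that it has the same covolume as $\Gamma$.

At each place of $\Q$, the Killing form defines a Haar measure on $\wt\bH$, which is preserved by all isomorphisms of algebraic groups over the local field.
Call these measures $\mu_\infty$ and $\mu_\ell$.
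Their product is the Tamagawa measure, by the product formula applied to the discriminant of the Killing form.
The Tamagawa number of $\wt\bH$ is one~\cite{Kot88}.
By strong approximation, the covolume of $\wt\bH(\Q) \cap C$ in $\wt\bH(\R)$ is therefore $\prod_\ell \mu_\ell(C_\ell)^{-1}$.
The same number is obtained for $\wt\bH'(\Q) \cap C'$.

It remains to compare the kernels of $\varphi$ and $\varphi'$ on these two lattices.
Write $\wt\bH = \operatorname{Res}_{F/\Q} \wt{\mathbf G}$ with $\wt{\mathbf G}$ absolutely almost simple, and let $M$ be the centre of $\wt{\mathbf G}$.
The first kernel is $M(F)$.
Over $\overline\Q$, the group $M$ is cyclic or isomorphic to $(\Z/2)^2$.
In both cases, Chebotarev's theorem gives
\[ |M(F)| = \gcd\nolimits_{\mathfrak p} |M(F_{\mathfrak p})|, \]
where $\mathfrak p$ runs over the finite places of $F$.
The groups $M(F_{\mathfrak p})$ are the groups of $\Q_\ell$-points of the centres of the $\Q_\ell$-simple factors of $\wt\bH_{\Q_\ell}$, for varying $\ell$.
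So the right-hand side is the same for $\wt\bH'$.
The claim follows.

\subsection*{Step II: the target of the period map}

The image of $\rho$ need not lie in $\Gamma'$, but it lies in
\[ \Lambda \coloneqq \big\{ \gamma \in \bH'(\Q)^+ \;\big|\; \gamma \in \varphi'(C'_\ell) \text{ for all } \ell \big\}. \]
This is a torsion-free group with $\Gamma' \subset \Lambda \subset \bH'(\Z)$.
We claim that $t \coloneqq [\Lambda : \Gamma'] \le 2$.

Define $F'$ and $M'$ for $\wt\bH'$ as above.
The connecting homomorphism and Shapiro's lemma embed $\Lambda / \Gamma'$ in the kernel of
\[ H^1(F', M') \longrightarrow \prod_{\mathfrak p} H^1(F'_{\mathfrak p}, M'). \]
Treat each primary component $M''$ of $M'$ separately, and let $\Delta \subset \Aut(M'')$ be the image of the Galois group.
By Chebotarev's theorem and inflation--restriction, its contribution to the kernel lies in $H^1(\Delta, M'')$.
If $M'' = \Z / p^r$, this group vanishes for odd $p$ and has order at most two for $p = 2$~\cite[Lemma~9.1.4]{NSW08}.
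If $M'' = (\Z/2)^2$, it vanishes because $M''$ is a free module over the $\mathbb F_2$-group ring of a Sylow $2$-subgroup of $\Delta$.
This proves the claim.

Put $Z \coloneqq \Lambda \bs \cD'$.
By assumption, $\Phi$ induces a finite map $f \colon X \to Z$ between manifolds of dimension $n$.
So $f$ is surjective, and $Z$ is compact and hence projective.
Step~I, the Gauss--Bonnet theorem and~\ref{H3} give
\begin{equation} \label{chi}
\chi(X) = \chi(Y) = \chi(\Gamma' \bs \cD') = t \cdot \chi(Z).
\end{equation}

\subsection*{Step III: $f$ is \'etale}

As $f$ is finite, $f_* \C_X[n]$ is a perverse sheaf.
Its characteristic cycle is effective and contains the zero section of $T^* Z$ with multiplicity $\deg f$.
By Kashiwara's index theorem~\cite{Kas85}, its intersection number with the zero section is $(-1)^n \chi(X)$.
The bundle $T^* Z$ is nef, so every $n$-dimensional conic subvariety has nonnegative intersection with the zero section~\cite[Proposition~2.3]{DPS94}.
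Hence
\[ (-1)^n \chi(X) \ge \deg f \cdot (-1)^n \chi(Z) > 0. \]
Comparing with~\eqref{chi}, we get $\deg f \le t \le 2$.

If $\deg f = 1$, then $f$ is an isomorphism.
If $\deg f = 2$, then $t = 2$, and $f$ is a double cover branched along a smooth divisor $R \subset Z$.
We have $\chi(X) = 2 \chi(Z) - \chi(R)$, so $\chi(R) = 0$ by~\eqref{chi}.
Each component $R_i$ of $R$ is K\"ahler hyperbolic, being a submanifold of $Z$.
Therefore $(-1)^{n-1} \chi(R_i) > 0$ by~\cite[Theorem~0.4.A]{Gro91}, and $R$ must be empty.

In both cases $f$ is \'etale.
So $\Phi$ is a covering of the simply connected manifold $\cD'$, that is, an isomorphism. \qed

\section{Identification of the domain and proof of the main result} \label{sec domain}

We keep the notation from the proof of Theorem~\ref{period}.
Let $\Sigma$ be the set of indices $v$ with $\dim \cD'_v > 0$.
For $v \in \Sigma$, the Bergman form of $\cD'_v$ pulls back to a closed semipositive $(1,1)$-form on $X$.
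Denote its class by $\omega_v$.
For a class $a$ of degree two, let $\nu(a)$ be the largest $k$ with $a^k \ne 0$.
For the class of a semipositive form on a compact K\"ahler manifold, this is the maximal rank of the form.
So~\eqref{rank} becomes
\begin{equation} \label{nu}
\nu \Big( \sum_{v \in J} \omega_v \Big) = \min \Big( n,\ \sum_{v \in J} \dim \cD'_v \Big) \qquad \text{for all } J \subset \Sigma.
\end{equation}

We use two more observations.
First, an irreducible domain belonging to a real form of $G$ is determined by its dimension.
(In type $D_4$, the candidates are isomorphic by triality.)
Second, if the $\omega_v$ span $H^2(X, \C)$, then the map $X \to \rho(\pi) \bs \cD'$ contracts no curve, so that $\Phi$ has discrete fibres.

\subsection{Reducible domains}

\begin{prp} \label{reducible}
In case~\ref{adm.red} of Definition~\ref{adm}, we have $\cD' \cong \cD$, and $\Phi$ has discrete fibres.
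\end{prp}

\begin{proof}
By Theorem~\ref{vanishing}\ref{van.3}, the K\"ahler classes $h_1, \dots, h_m$ of the factors of $\cD$ form a basis of $H^2(Y, \C)$.
They satisfy $h_i^{d_i + 1} = 0$ and $\prod_i h_i^{d_i} \ne 0$.
Hence for arbitrary complex coefficients,
\begin{equation} \label{nuY}
\nu \Big( \sum_i c_i h_i \Big) = \sum_{c_i \ne 0} d_i.
\end{equation}
Identify the cohomology rings of $X$ and $Y$ by~\ref{H3}.

Let $v \in \Sigma$.
Since $n > \max \mathsf d(G)$, formula~\eqref{nu} gives $\nu(\omega_v) = \dim \cD'_v \in \mathsf d(G)$.
This number is not a sum of two or more of the $d_i$.
By~\eqref{nuY}, the class $\omega_v$ is a nonzero multiple of a single $h_{i(v)}$, and $\dim \cD'_v = d_{i(v)}$.

If $i(u) = i(v) = i$ for $u \ne v$, then $\omega_u + \omega_v$ is a multiple of $h_i$, so $\nu(\omega_u + \omega_v) \le d_i$.
But~\eqref{nu} gives the value $\min(n, 2 d_i) > d_i$.
Thus $v \mapsto i(v)$ is injective.
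It is surjective because $\dim \cD' \ge n$.
Hence $\cD' \cong \cD$, and the $\omega_v$ span $H^2(X, \C)$.
\end{proof}

\subsection{Irreducible domains}

Here $b_2(X) = 1$, and classes of degree two cannot separate the factors of $\cD'$.
We use Schubert classes of higher degree instead.
The comparison of two Schubert bases is reminiscent of the work of Paranjape and Srinivas on self-maps of flag varieties~\cite{PS89}.

\begin{prp} \label{irreducible}
In case~\ref{adm.irr} of Definition~\ref{adm}, we have $\cD' \cong \cD$, and $\Phi$ has discrete fibres.
\end{prp}

\begin{proof}
In all four cases $n = \max \mathsf d(G)$.
Set $j = 2, 3, 3, 5$, respectively.
Then $b_{2j}(\check\cD) = 2$, and $2j$ lies in the range of Theorem~\ref{vanishing}\ref{van.3}.
Together with~\ref{H3}, we get
\begin{equation} \label{betti}
b_2(X) = 1 \qquad \text{and} \qquad b_{2j}(X) = b_{2j}(\check\cD) = 2.
\end{equation}
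For $v \in \Sigma$, the class $\omega_v$ is nonzero by~\eqref{nu}, so it spans $H^2(X, \C)$.
It follows that $\Phi$ has discrete fibres and that $\nu(\omega_v) = n$.
Thus $\dim \cD'_v \ge n$, and $\cD'_v \cong \cD$ by maximality.
We have to show that $|\Sigma| = 1$.
Suppose to the contrary that $1, 2 \in \Sigma$.

Apply Theorem~\ref{kostant} to $\check\cD$.
For $w \in W_k$, choose a local frame $(\zeta_a)$ of $\mathcal U_w|_\cD$ that is orthonormal for the Bergman metric, and put
\[ \sigma_w \coloneqq (\sqrt{-1})^{k^2} \sum_a \zeta_a \wedge \overline{\zeta_a}. \]
This is an invariant $(k,k)$-form on the symmetric space $\cD$, so it is closed.
Let $a_w$ and $b_w$ be the classes in $H^{2k}(X, \R)$ of $\Phi_1^* \sigma_w$ and $\Phi_2^* \sigma_w$.

Let $w \in W_j$, $w' \in W_{n-j}$ and $u, v \in \{ 1, 2 \}$.
With $(\zeta'_b)$ an orthonormal frame of $\mathcal U_{w'}$, we have
\begin{equation} \label{squares}
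\Phi_u^* \sigma_w \wedge \Phi_v^* \sigma_{w'} = (\sqrt{-1})^{n^2} \sum_{a, b} \big( \Phi_u^* \zeta_a \wedge \Phi_v^* \zeta'_b \big) \wedge \overline{\big( \Phi_u^* \zeta_a \wedge \Phi_v^* \zeta'_b \big)}.
\end{equation}
This form is nonnegative.
It is positive exactly where $\Phi_u^* \mathcal U_w \wedge \Phi_v^* \mathcal U_{w'} \ne 0$.

Consider first the case $u = v$.
The wedge product of $j$-forms and $(n-j)$-forms on $\check\cD$ is a perfect equivariant pairing, and both decompositions are multiplicity-free.
So there is a bijection $W_j \to W_{n-j}$, $w \mapsto w^*$, such that $\mathcal U_w \wedge \mathcal U_{w'} \ne 0$ if and only if $w' = w^*$.
As $\Phi_1$ and $\Phi_2$ are generically local isomorphisms,
\begin{equation} \label{pure}
a_w \cdot a_{w'} \text{ and } b_w \cdot b_{w'} \text{ are positive if } w' = w^*, \text{ and zero otherwise.}
\end{equation}

For the case $u \ne v$, apply Proposition~\ref{transverse} to the subvariety
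\[ \Omega_w \times \Omega_{w'} \times \prod_{v > 2} \check\cD'_v \subset \check\cD', \]
which has codimension $n$.
We find a point of $\wt X$ at which $\Phi$ meets a translate transversally.
There, the pull-backs of the determinants of the two conormal spaces have nonzero wedge product.
These determinants lie in $\mathcal U_w$ and $\mathcal U_{w'}$, so~\eqref{squares} is positive at this point.
The same holds with the two factors exchanged.
Therefore
\begin{equation} \label{mixed}
a_w \cdot b_{w'} > 0 \quad \text{and} \quad b_w \cdot a_{w'} > 0 \qquad \text{for all } w \in W_j,\ w' \in W_{n-j}.
\end{equation}

Write $W_j = \{ y, z \}$.
By~\eqref{pure} the classes $a_y$ and $a_z$ are linearly independent, and by~\eqref{betti} they form a basis of $H^{2j}(X, \R)$.
So $b_y = c_y a_y + c_z a_z$ with $c_y, c_z \in \R$.
Intersecting with $a_{y^*}$ and $a_{z^*}$, we see from~\eqref{pure} and~\eqref{mixed} that $c_y, c_z > 0$.
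But then
\[ 0 = b_y \cdot b_{z^*} = c_y \, (a_y \cdot b_{z^*}) + c_z \, (a_z \cdot b_{z^*}) > 0, \]
which is absurd.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}

Theorem~\ref{period} provides the map $\Phi \colon \wt X \to \cD'$.
By Propositions~\ref{reducible} and~\ref{irreducible}, it satisfies the hypotheses of Theorem~\ref{etale}.
Hence $\wt X \cong \cD$, and $X$ is aspherical.
A finite index subgroup of $\pi_1(X)$ is finitely generated and linear, so $\pi_1(X)$ is residually finite.
Finally, Hirzebruch's proportionality principle and the equality $\chi(X) = \chi(Y)$ show that all Chern numbers agree. \qed

\section{Proofs of the corollaries}

By Theorem~\ref{main}, it suffices to check admissibility.
Note that condition~\ref{adm.red} of Definition~\ref{adm} holds as soon as $m \ge 2$, $\rk \cD \ge 3$ and every $d_i$ equals $\max \mathsf d(G)$.

\subsection*{Proof of Corollaries~\ref{polydisc} and~\ref{BCE}}

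In these cases $\mathsf d(G)$ has only one element.
The polydisc has $m = \rk \cD = n \ge 3$, so it is admissible.
In Corollary~\ref{BCE}, every factor has rank at least two, so $\cD$ is admissible if $m \ge 2$.
For $m = 1$, the stated exceptions are the domains of these types that do not appear in Definition~\ref{adm}\ref{adm.irr}.
All of them have rank at most six. \qed

\subsection*{Proof of Corollary~\ref{AD}}

In the first two cases, $\cD_0$ has rank at least two and dimension $\max \mathsf d(G)$, and we conclude in the same way.
In case~\ref{balls}, we have $\rk \cD = m \ge 3$ and $n = mq > (q+1)^2/4 \ge \max \mathsf d(G)$.
Suppose that $a(q + 1 - a)$ is a multiple of $q$, where $1 \le a \le q$.
Then $q$ divides $a(a - 1)$.
Since $q$ is a prime power, this forces $a \in \{ 1, q \}$, and so $a(q + 1 - a) = q$.
Hence no sum of two or more of the $d_i$ lies in $\mathsf d(G)$. \qed

\begin{thebibliography}{HLPSV25}

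\bibitem[Aka12]{Aka12} M.~Aka, \emph{Profinite completions and Kazhdan's property (T)}, Groups Geom. Dyn. \textbf{6} (2012).

\bibitem[AM69]{AM69} M.~Artin and B.~Mazur, \emph{Etale homotopy}, Lecture Notes in Math. 100, Springer, 1969.

\bibitem[BT19]{BT19} B.~Bakker and J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. \textbf{217} (2019).

\bibitem[BW00]{BW00} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BMRS20]{BMRS20} M.~R. Bridson, D.~B. McReynolds, A.~W. Reid and R.~Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. \textbf{192} (2020).

\bibitem[Cas76]{Cas76} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976).

\bibitem[Cat25]{Cat25} F.~Catanese, \emph{Irrational pencils, and characterization of varieties isogenous to a product, via the profinite completion of the fundamental group}, with an appendix by P.~Zalesskii, arXiv:2512.18798.

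\bibitem[Dem85]{Dem85} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985).

\bibitem[DPS94]{DPS94} J.-P. Demailly, Th.~Peternell and M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[DHZ26]{DHZ26} Y.~Du, F.~Hao and K.~Zhu, \emph{Profinite non-rigidity of arithmetic lattices and the K\"ahler property}, arXiv:2609.31523.

\bibitem[Gri70]{Gri70} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES \textbf{38} (1970).

\bibitem[Gro91]{Gro91} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[GMST24]{GMST24} S.~Grushevsky, G.~Mondello, R.~Salvati Manni and J.~Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

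\bibitem[HLPSV25]{HLPSV25} S.~Hughes, C.~Llosa Isenrich, P.~Py, M.~Stover and S.~Vidussi, \emph{Profinite rigidity of K\"ahler groups: Riemann surfaces and subdirect products}, arXiv:2501.13761.

\bibitem[JY85]{JY85} J.~Jost and S.-T. Yau, \emph{A strong rigidity theorem for a certain class of compact complex analytic surfaces}, Math. Ann. \textbf{271} (1985).

\bibitem[KaKiKo24]{KKK24} H.~Kammeyer, S.~Kionke and R.~K\"ohl, \emph{Profiniteness of higher rank volume}, arXiv:2412.13056.

\bibitem[Kas85]{Kas85} M.~Kashiwara, \emph{Index theorem for constructible sheaves}, Ast\'erisque \textbf{130} (1985).

\bibitem[Kaz83]{Kaz83} D.~Kazhdan, \emph{On arithmetic varieties, II}, Israel J. Math. \textbf{44} (1983).

\bibitem[KU23]{KU23} N.~Khelifa and D.~Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[Kos61]{Kos61} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

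\bibitem[Kot88]{Kot88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988).

\bibitem[LS18]{LS18} A.~Langer and C.~Simpson, \emph{Rank $3$ rigid representations of projective fundamental groups}, Compos. Math. \textbf{154} (2018).

\bibitem[Lin26]{LR26} \emph{Linear representations and profinite completions, I and II}, preprints, arXiv:2612.33192 and arXiv:2612.34979.

\bibitem[LMW20]{LMW20} Y.~Liu, L.~Maxim and B.~Wang, \emph{Aspherical manifolds, Mellin transformation and a question of Bobadilla--Koll\'ar}, arXiv:2006.09295.

\bibitem[Mar91]{Mar91} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[MS10]{MS10} J.~S. Milne and J.~Suh, \emph{Nonhomeomorphic conjugates of connected Shimura varieties}, Amer. J. Math. \textbf{132} (2010).

\bibitem[Mok85]{Mok85} N.~Mok, \emph{The holomorphic or antiholomorphic character of harmonic maps into irreducible compact quotients of polydiscs}, Math. Ann. \textbf{272} (1985).

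\bibitem[NSW08]{NSW08} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[PS89]{PS89} K.~H. Paranjape and V.~Srinivas, \emph{Self maps of homogeneous spaces}, Invent. Math. \textbf{98} (1989).

\bibitem[PR94]{PR94} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Sim88]{Sim88} C.~Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem[Siu80]{Siu80} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980).

\bibitem[Siu81]{Siu81} Y.-T. Siu, \emph{Strong rigidity of compact quotients of exceptional bounded symmetric domains}, Duke Math. J. \textbf{48} (1981).

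\bibitem[Spi19]{Spi19} R.~Spitler, \emph{Profinite completions and representations of finitely generated groups}, Ph.D. thesis, Purdue University, 2019.

\bibitem[Sto22]{Sto22} M.~Stover, \emph{Algebraic fundamental groups of fake projective planes}, arXiv:2205.13991.

\bibitem[Vin71]{Vin71} \`E.~B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. \textbf{5} (1971).

\bibitem[VZ84]{VZ84} D.~Vogan and G.~Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. \textbf{53} (1984).

\end{thebibliography}

\end{document}
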